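\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathsf H}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\hgt}{\operatorname{ht}}
\title{Optimal low-energy decompositions of sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that every set of $n$ rational numbers is the union of a set with
additive energy $O_\varepsilon(n^{7/3+\varepsilon})$ and a set with
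multiplicative energy $O_\varepsilon(n^{7/3+\varepsilon})$. The exponent matches
an example of Balog and Wooley, so this solves their decomposition problem over
the integers. For $k$-fold energies we obtain the optimal exponent $(4k-1)/3$.
The proof combines a structure theorem for large energy in abelian groups with
a $p$-adic incidence theorem. The latter uses Vojta's height inequality,
recently proved by OpenAI. As an application, every set of $n$ integers contains
an additive or a multiplicative Sidon set of size $n^{5/9-o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}
For a finite set $A\subset\Q$ and an integer $k\ge1$, let
\begin{align*}
 E_k^+(A)&=\#\{(x_1,\dots,x_{2k})\in A^{2k}:x_1+\dots+x_k=x_{k+1}+\dots+x_{2k}\},\\
 E_k^\times(A)&=\#\{(x_1,\dots,x_{2k})\in A^{2k}:x_1\cdots x_k=x_{k+1}\cdots x_{2k}\}.
\end{align*}
Both energies have order $|A|^{2k-1}$ when $A$ is the union of an arithmetic and
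a geometric progression of equal length. Balog and Wooley \cite{BW} discovered
that every set can nevertheless be cut into a part of small additive energy and
a part of small multiplicative energy. They raised the problem of finding the
best exponent. We determine it for sets of integers and rationals, for every $k$.

\begin{theorem}\label{thm:main}
Let $k\ge2$, $0\le\alpha\le1/3$ and $\varepsilon>0$. Every set $A$ of $n$
rational numbers has a partition $A=B\sqcup C$ with
\begin{equation}\label{eq:main}
 E_k^+(B)\ll_{k,\varepsilon}n^{2k-1-2\alpha(k-1)+\varepsilon},\qquad
 E_k^\times(C)\ll_{k,\varepsilon}n^{k+\alpha(k-1)+\varepsilon}.
\end{equation}
In particular, $\alpha=1/3$ gives
\begin{equation}\label{eq:symmetric}
 \max\{E_k^+(B),E_k^\times(C)\}\ll_{k,\varepsilon}n^{(4k-1)/3+\varepsilon}.
\end{equation}
\end{theorem}

The two exponents in \eqref{eq:main} cannot both be lowered, for any $k$ and
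$\alpha$. Following \cite{BW}, take
\[
 A=\{(2j-1)2^i:1\le j\le P,\ 0\le i<G\},\qquad n=PG,\qquad G\asymp n^\alpha.
\]
If $|B|\ge n/2$, then Cauchy--Schwarz for each $i$, followed by convexity, gives
$E_k^+(B)\gg_kGP^{2k-1}$. If $|C|\ge n/2$, then $E_k^\times(C)\gg_kn^kG^{k-1}$,
because $A$ has at most $kGP^k$ products of length $k$. These are the right
sides of \eqref{eq:main} with $\varepsilon=0$.

Theorem~\ref{thm:main} rests on an incidence estimate. Fix $m\ge2$. For a finite
nonempty $G\subset\Q^\times$, define its \emph{capacity} by
\begin{equation}\label{eq:capacity}
 \Psi_m(G)=\max_f\Bigl(\sum_{x_1\cdots x_m=x_{m+1}\cdots x_{2m}}
      f(x_1)\cdots f(x_{2m})\Bigr)^{-1/m},
\end{equation}
where $f$ runs over the probability distributions on $G$. Put
$\Psi_m(\varnothing)=0$. The capacity is at most $|G|$, and it is much smaller
when $G$ has few $m$-fold products.

A \emph{flag} is a pair $(z,\ell)$, where $z\in\Q^2$ and $\ell$ is a line through
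$z$ with slope in $\Q^\times$. For a finite set $\Omega$ of flags, let
$\mathcal L(\Omega)$ be its set of lines, and let $\Omega_z$ be the set of slopes
of its flags at the point $z$. Set
\begin{equation}\label{eq:cost}
 \cost(\Omega)=|\mathcal L(\Omega)|+\sum_{z\in\Q^2}\Psi_m(\Omega_z).
\end{equation}

\begin{theorem}\label{thm:incidence}
For every $m\ge2$ and $0<\theta<1$ there is $c>0$ such that every finite set
$\Omega$ of flags satisfies
\begin{equation}\label{eq:incidence}
 \cost(\Omega)\ge c|\Omega|^{1-\theta}.
\end{equation}
\end{theorem}

Thus, if the lines of a rational configuration are polynomially rich, the slopes
at a typical point have almost the largest possible capacity.

Both theorems depend on one deep external result. This is Vojta's height
inequality for rational points with empty boundary, which we quote from OpenAI's
recent preprint \cite{OAI} as Theorem~\ref{thm:vojta}. It enters only through
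Lemma~\ref{lem:sieve}. In Theorem~\ref{thm:few} we prove \eqref{eq:main} without
it when each element of $A$ has at most $\delta\log n$ prime factors.

\subsection{Background and related work}
For $k=2$ and $A\subset\mathbb R$, Balog and Wooley \cite{BW} obtained a partition
in which both energies are at most $n^{3-\delta+o(1)}$, with $\delta=2/33$. Their
example shows that $\delta\le2/3$. The admissible value was raised to $1/5$ by
Konyagin--Shkredov \cite{KS}, to $1/4$ by Rudnev--Shkredov--Stevens \cite{RSS},
to $7/26$ by Shakan \cite{Shakan}, and to $3/11$ by Xue \cite{Xue}. We know of no
better published value for integers. Estimate \eqref{eq:symmetric} gives
$\delta=2/3$.

For large $k$ and $A\subset\Z$, Mudgal \cite{Mudgal1,Mudgal2} proved
decompositions with both energies $O_k(n^{2k-\eta_k})$, where $\eta_k$ tends to
infinity at a rate of order $\log k/\log\log k$. By \eqref{eq:symmetric}, the
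supremum of the admissible $\eta_k$ is $(2k+1)/3$.

The exponents in \eqref{eq:symmetric} have appeared before for integers with
$o(\log n/\log\log n)$ prime factors. For such sets,
Hanson--Rudnev--Shkredov--Zhelezov \cite{HRSZ} showed that either
$|AA|\ge n^{5/3-o(1)}$ or a large subset has additive energy at most
$n^{7/3+o(1)}$. Agrawal--Bloom--Petridis \cite{ABP} treated higher orders. These
arguments cover the set by cosets of a multiplicative group of small rank and
then apply bounds for unit equations. Theorem~\ref{thm:main} has no hypothesis
on prime factors, and it uses energy in place of the product set.

Some arithmetic input is necessary. Bloom, Sawin, Schildkraut and Zhelezov
\cite{BSSZ} constructed sets of $n$ real numbers with only
$n^{O(\log k/\log\log k)}$ sums and products of length $k$. By Cauchy--Schwarz,
\eqref{eq:symmetric} therefore fails over $\mathbb R$ for large $k$. We make no
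claim about the real exponent for $k=2$.

\subsection{Arithmetic of the slopes}
Our starting point is the proof by Xie and Zhang \cite[Section~4]{XZ} of the
sharp threefold energy bound on lattice circles. They split a circle according
to divisibility by one prime, so that the term linear in one of the parts drops
out of the sixth moment. They apply the resulting recurrence at a divisor where
the normalized energy is extremal. They finish by bounding the share of the
circle that lies in one residue class.

We carry out these three steps for the slopes of an incidence configuration.
The vanishing of the linear term gives the recurrence \eqref{eq:recurrence} for
capacities. At a subconfiguration minimizing
$\cost(\Omega)/|\Omega|^{1-\theta}$, the recurrence confines the valuation of the
slope at each prime $p$ to a window of some width $w_p$
(Proposition~\ref{prop:valuations}). Minimality also forces a fixed share of the
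slopes into boundedly many classes to relative precision $p^{-Jw_p}$, where $J$
is as large as we wish (Proposition~\ref{prop:residues}). The rotation count that
excludes concentration in \cite{XZ} needs the complete circle. For arbitrary sets
we use Vojta's inequality in its place.

To reach Theorem~\ref{thm:main}, we show in Proposition~\ref{prop:structure} that
large energy produces a graph whose product fibres are large and have very small
capacity. No power of $n$ is lost in this step, which is why the final exponent
is sharp.

Several ingredients have earlier sources. Separating an energy by valuations goes
back to Chang \cite{Chang}. The configuration \eqref{eq:elekes} is a variant of
that of Elekes \cite{Elekes}. The principle that extremal subgraphs expand is due
to Koml\'os and Szemer\'edi \cite{KomSz}. The proof of
Proposition~\ref{prop:structure} uses entropy increments in the manner of
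Kaimanovich--Vershik \cite{KV}, and compares energies of different orders as
Bateman--Katz \cite{BK} do. Silverman \cite{Silverman05} applied Vojta's
inequality on blow-ups to bound common divisors. Zhang and Zhang \cite{ZZ}
recently combined extremizers, valuations and Vojta's inequality to prove
Bourgain's conjecture for eigenfunctions on the two-torus.

\subsection{Organization}
Section~\ref{sec:prelim} contains the recurrence and the consequence of Vojta's
inequality that we need. Sections~\ref{sec:incidence} and~\ref{sec:main} prove
Theorems~\ref{thm:incidence} and~\ref{thm:main}. Section~\ref{sec:few} treats
sets with few prime factors. Section~\ref{sec:applications} gives the application
to Sidon sets.

\section{Preliminaries}\label{sec:prelim}
Logarithms are natural, and $v_p$ is the $p$-adic valuation.

\subsection{Capacity and a recurrence at one prime}
Let $\mathbb G$ be a discrete abelian group, written multiplicatively, and give
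its dual the Haar probability measure. For finitely supported
$f:\mathbb G\to[0,\infty)$, put $N(f)=\|\widehat f\|_{2m}$. Then $N(f)\le\sum f$,
and the sum in \eqref{eq:capacity} equals $N(f)^{2m}$. We therefore define
$\Psi_m(G)=\max_fN(f)^{-2}$ in any such group. The capacity is monotone under
inclusion and invariant under the maps $x\mapsto ax^{\pm1}$. It is at least $1$
on nonempty sets.

\begin{lemma}\label{lem:recurrence}
Let $p$ be a prime, $t\in\Z$ and $r\ge0$. Suppose that the finite sets
$G_0,G_1\subset\Q^\times$ satisfy $|v_p-t|\le r$ on $G_0$ and $|v_p-t|>2mr$ on
$G_1$. Then
\begin{equation}\label{eq:recurrence}
 \Psi_m(G_0\cup G_1)\ge\Psi_m(G_0)+4^{-m}\Psi_m(G_1).
\end{equation}
\end{lemma}
\begin{proof}
We may assume that both sets are nonempty. Let $f_i\ge0$ be supported on $G_i$,
and put $a=N(f_0)$, $b=N(f_1)$. If $x_1\cdots x_m=x_{m+1}\cdots x_{2m}$ and all
but one of the entries lie in $G_0$, the remaining entry satisfies
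$|v_p-t|\le(2m-1)r$. Hence $N(f_0+f_1)^{2m}$ has no term linear in $f_1$.
H\"older's inequality gives
\[
 N(f_0+f_1)^{2m}\le\sum_{j\ne1}\binom{2m}ja^{2m-j}b^j\le(a^2+4^mb^2)^m.
\]
For the last step, the sum is at most $a^{2m}+4^ma^{2m-2}b^2$ if $b\le a$, and at
most $4^mb^{2m}$ otherwise.

Now take $f_0,f_1$ to be multiples of optimal distributions, with total masses
$\Psi_m(G_0)$ and $4^{-m}\Psi_m(G_1)$. Let $S$ be the right side of
\eqref{eq:recurrence}. Then $a^2+4^mb^2=S$, so the probability distribution
$f=(f_0+f_1)/S$ has $N(f)^2\le1/S$.
\end{proof}

We write $\HH$ for Shannon entropy. If $V$ takes finitely many values and $g$ is
positive on them, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
 \HH(V)+\EE\log g(V)\le\log\sum_vg(v).
\end{equation}

\subsection{Heights and congruences}
For $a/b$ in lowest terms, let $\hgt(a/b)=\log\max(|a|,|b|)$. Thus
\begin{equation}\label{eq:height}
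 \hgt(x)\le\sum_p|v_p(x)|\log p\qquad(x\in\Q^\times).
\end{equation}
The next statement was conjectured by Vojta \cite{Vojta}. It is the case of
\cite[Theorem~A]{OAI} with empty boundary and points of degree one. See also
\cite[Theorem~V$_0$]{ZZ}.

\begin{theorem}[\cite{OAI}]\label{thm:vojta}
Let $X$ be a smooth, geometrically integral projective variety over $\Q$, let
$\mathcal A$ be an ample divisor, and let $\epsilon>0$. There is a proper closed
subset $Z\subset X$ such that
\[
 h_{K_X}(P)\le\epsilon h_{\mathcal A}(P)+O(1)\qquad(P\in X(\Q)\setminus Z).
\]
\end{theorem}

\begin{lemma}\label{lem:sieve}
For every $M\ge3$ there are a nonzero polynomial $\Phi_M\in\Q[t_1,\dots,t_M]$ and
a constant $C_M>0$ with the following property. Let
$s_1,\dots,s_M\in\Q^\times$ satisfy $\Phi_M(s_1,\dots,s_M)\ne0$. For each $p$ in a
finite set of primes, let $e_p\ge1$ be an integer and let $\Pi_p$ be a partition
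of $\{1,\dots,M\}$ into $|\Pi_p|$ blocks. Assume that $v_p(s_i/s_j-1)\ge e_p$
whenever $i$ and $j$ lie in the same block of $\Pi_p$. Then
\begin{equation}\label{eq:sieve}
 \sum_p(M-|\Pi_p|-1)e_p\log p\le3\sum_{i=1}^M\hgt(s_i)+C_M.
\end{equation}
\end{lemma}
\begin{proof}
Put $c_\Pi=M-|\Pi|$. Terms with $c_{\Pi_p}\le1$ are nonpositive, so we consider
only partitions with $c_\Pi\ge2$. Let $X_0=(\mathbf P^1)^M$, and let
$Y_\Pi\subset X_0$ be the locus where the coordinates in each block of $\Pi$
agree. It is smooth of codimension $c_\Pi$.

By resolution of singularities, there is a birational morphism $\pi:X\to X_0$
over $\Q$, with $X$ smooth and projective, that factors through the blow-up of
each $Y_\Pi$. Write $K_X=\pi^*K_{X_0}+D$, where $D$ is the effective Jacobian
divisor of $\pi$. The exceptional divisor of the blow-up of $Y_\Pi$ has
discrepancy $c_\Pi-1$, and the Jacobian divisor of $X$ over that blow-up is
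effective. Hence
\[
 D\ge(c_\Pi-1)\pi^{-1}(Y_\Pi)\qquad\text{for every }\Pi,
\]
where $\pi^{-1}(Y_\Pi)$ is the scheme-theoretic inverse image.

We use local heights of closed subschemes, which are additive, monotone and
functorial \cite[Theorem~2.1]{Silverman87}. They give constants $\gamma_v$, zero
for all but finitely many places $v$, such that
\[
 \lambda_{D,v}(P)\ge\max\Bigl\{0,\max_\Pi\,(c_\Pi-1)\lambda_{Y_\Pi,v}(\pi(P))\Bigr\}-\gamma_v
\]
for $P$ outside the support of $D$. Suppose $\pi(P)=(s_1,\dots,s_M)$, with
$s_i=a_i/b_i$ in lowest terms. We may take $\lambda_{Y_\Pi,p}(\pi(P))$ to be the
minimum of $v_p(a_ib_j-a_jb_i)\log p$ over pairs $i\ne j$ in a common block.
Since $a_ib_j-a_jb_i=a_jb_i(s_i/s_j-1)$, this is at least $e_p\log p$ for
$\Pi=\Pi_p$. Summing over all places bounds the left side of \eqref{eq:sieve} by
\[
 h_D(P)+O(1)=h_{K_X}(P)+2\sum_i\hgt(s_i)+O(1).
\]

Fix an ample $\mathcal A$ on $X$. Since $\pi^*\mathcal O(1,\dots,1)$ is big, there
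is $C'>0$ with $h_{\mathcal A}(P)\le C'\sum_i\hgt(s_i)+O(1)$ outside a proper
closed set. Theorem~\ref{thm:vojta} with $\epsilon=1/C'$ now gives
\eqref{eq:sieve}. It remains to choose $\Phi_M$ vanishing on the images of the
closed sets that we have excluded, and on the locus over which $\pi$ is not an
isomorphism.
\end{proof}

\section{Proof of Theorem~\ref{thm:incidence}}\label{sec:incidence}
We deduce the theorem from two propositions about extremal configurations, which
are proved afterwards. Constants in this section may depend on $m$ and $\theta$,
but never on a prime.

For a nonempty finite set of flags, put
$\kappa(\Omega)=\cost(\Omega)/|\Omega|^{1-\theta}$. Call $\Omega$ \emph{minimal}
if no nonempty subset has a smaller value of $\kappa$. Every nonempty set of
flags contains a minimal set whose value of $\kappa$ is no larger than its own.

Let $\Omega$ be minimal. Let $(z,\ell)$ be a uniformly random flag of $\Omega$,
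write $z=(z_1,z_2)$, and let $s$ be the slope of $\ell$. Minimality says that
\begin{equation}\label{eq:minimal}
 \cost(F)\ge\PP(F)^{1-\theta}\cost(\Omega)\qquad(F\subset\Omega).
\end{equation}
Flags with a common value of $z_1$, or of $z_2$, have distinct lines. Flags with
a common slope have distinct points. In each case their number is at most
$\cost(\Omega)$, and therefore
\begin{equation}\label{eq:atoms}
 \PP(z_1=x),\ \PP(z_2=x),\ \PP(s=x)\le\kappa(\Omega)\qquad(x\in\Q).
\end{equation}

\begin{proposition}\label{prop:valuations}
There is $\gamma\in(0,1)$ with the following property. For every minimal $\Omega$
and every prime $p$, there are integers $t_p$ and $w_p\ge0$ such that
\begin{equation}\label{eq:tail}
 \EE|v_p(s)-t_p|\le2w_p
\end{equation}
and, for every function $f:\Q^2\to\mathbb R$,
\begin{equation}\label{eq:spread}
 \EE\min\{|v_p(s)-f(z)|,w_p\}\ge\gamma w_p.
\end{equation}
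\end{proposition}

In particular, $w_p=0$ exactly when $v_p(s)$ is constant, and $t_p=w_p=0$ for all
but finitely many $p$.

\begin{proposition}\label{prop:residues}
For every integer $J\ge1$ there is an integer $R=R(J)\ge2$ with the following
property. If $\Omega$ is minimal, $\kappa(\Omega)\le1/R$ and $w_p>0$, then there
is a set $\Sigma_p\subset\Q^\times$ with $|\Sigma_p|\le R$ and
\begin{equation}\label{eq:residues}
 \PP\bigl(v_p(s/\sigma-1)\ge Jw_p\text{ for some }\sigma\in\Sigma_p\bigr)\ge\gamma/8.
\end{equation}
\end{proposition}

It is essential that the right side of \eqref{eq:residues} does not depend on $J$.

\begin{proof}[Proof of Theorem~\ref{thm:incidence}]
It suffices to bound $\kappa=\kappa(\Omega)$ from below for minimal $\Omega$.
Choose, in this order,
\[
 \rho=\gamma/8,\qquad J=\lceil16/\rho\rceil,\qquad R=R(J),\qquad
 M=\lceil4(R+1)/\rho\rceil.
\]
We may assume that $\kappa\le1/R$ and $\kappa\deg\Phi_M\le\rho/4$. Put
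\[
 s_0=\prod_pp^{t_p},\qquad\Lambda=\sum_pw_p\log p.
\]
By \eqref{eq:height} and \eqref{eq:tail},
\begin{equation}\label{eq:mean-height}
 \EE\hgt(s/s_0)\le2\Lambda.
\end{equation}

Let $s_1,\dots,s_M$ be independent copies of $s$, and let $\mathcal G$ be the
event $\Phi_M(s_1/s_0,\dots,s_M/s_0)\ne0$. By \eqref{eq:atoms} and the
Schwartz--Zippel lemma, $\PP(\mathcal G^c)\le\kappa\deg\Phi_M\le\rho/4$.

For a prime with $w_p>0$, let $N_p$ count the indices $i$ for which $s_i$
satisfies the condition in \eqref{eq:residues}. Assign each such index to one
suitable $\sigma\in\Sigma_p$, and group together the indices with the same
$\sigma$. Leave all other indices as singletons. This partition has at most
$R+M-N_p$ blocks, and $s_i/s_j\in1+p^{Jw_p}\Z_p$ within each block. On
$\mathcal G$, Lemma~\ref{lem:sieve} gives
\begin{equation}\label{eq:sample}
 \sum_{p:\,w_p>0}(N_p-R-1)Jw_p\log p\le3\sum_{i=1}^M\hgt(s_i/s_0)+C_M.
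\end{equation}
By \eqref{eq:residues} and the choice of $M$,
\[
 \EE\bigl[\mathbf1_{\mathcal G}(N_p-R-1)\bigr]
 \ge\rho M-M\,\PP(\mathcal G^c)-(R+1)\ge\rho M/2.
\]
Multiply \eqref{eq:sample} by $\mathbf1_{\mathcal G}$, take expectations and use
\eqref{eq:mean-height}. This yields $8M\Lambda\le6M\Lambda+C_M$, and hence
$\EE\hgt(s/s_0)\le C_M/M$.

Thus, with probability at least $1/2$, the number $s/s_0$ has height at most
$2C_M/M$. There are finitely many such rationals, say $N_0$. By
\eqref{eq:atoms}, $\kappa\ge1/(2N_0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:valuations}}
\begin{proof}
Write $v=v_p(s)$ and $\mu=(4^{m+1}m)^{-1/\theta}$. Let $a$ be the least integer
with $\PP(v\le a)\ge\mu/2$, and let $b$ be the greatest integer with
$\PP(v\ge b)\ge\mu/2$. Then $\PP(v<a)+\PP(v>b)<\mu<1$, so $a\le b$. Put $t_p=a$
and $w_p=w=b-a$.

Let $\tau(r)=\PP(|v-a|>r)$, so that $\tau(w)\le\mu$. For $r\ge0$, the sets of flags
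$F_0=\{|v-a|\le r\}$ and $F_1=\{|v-a|>2mr\}$ have no line in common. Applying
Lemma~\ref{lem:recurrence} at every point gives
\[
 \cost(\Omega)\ge\cost(F_0)+4^{-m}\cost(F_1).
\]
By \eqref{eq:minimal}, it follows that $1\ge1-\tau(r)+4^{-m}\tau(2mr)^{1-\theta}$.
If $\tau(r)\le\mu$, then
\[
 \tau(2mr)^{1-\theta}\le4^m\tau(r)\le\frac{\tau(r)^{1-\theta}}{4m},
 \qquad\text{so}\qquad\tau(2mr)\le\frac{\tau(r)}{4m}.
\]
When $w=0$ this forces $\tau(0)=0$. When $w>0$, iteration gives
\[
 \EE|v-a|=\int_0^\infty\tau(r)\,dr
 \le w+\sum_{j\ge0}(2m)^{j+1}w\,(4m)^{-j}\mu=w+4m\mu w\le2w.
\]
This proves \eqref{eq:tail}.

For \eqref{eq:spread} we may assume $w>0$. For real $t\in[a,b)$, let
\[
 F_-=\{v\le t,\ f(z)\le t\},\qquad F_+=\{v>t,\ f(z)>t\}.
\]
Put $q_\pm=\PP(F_\pm)$ and $\chi(t)=1-q_--q_+$. The definitions of $a$ and $b$
give $q_\pm\ge\mu/2-\chi(t)$. The sets $F_\pm$ share neither points nor lines,
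so the sum of their costs is at most $\cost(\Omega)$. Since
$\min(q_-,q_+)\le1/2$, \eqref{eq:minimal} gives
\[
 1\ge q_-^{1-\theta}+q_+^{1-\theta}
  \ge1-\chi(t)+(2^\theta-1)\bigl(\mu/2-\chi(t)\bigr).
\]
Hence $\chi(t)\ge\gamma:=(1-2^{-\theta})\mu/2$. Now $\chi(t)$ is the probability
that $t$ separates $v$ from $f(z)$. Integrating over $t\in[a,b)$ proves
\eqref{eq:spread}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:residues}}
Let $\nu_\ell$ be the conditional distribution of $z$ given $\ell$. We first show
that a line of a minimal configuration rarely concentrates in a small set of
points.

\begin{lemma}\label{lem:expansion}
Let $\Omega$ be minimal and $0<\lambda,\mu\le1$. Let $P_1,P_2,\dots$ be disjoint
subsets of $\Q^2$ with $\PP(z\in P_i)\le\mu$. Then
\[
 \PP\bigl(z\in P_i\text{ and }\nu_\ell(P_i)>\lambda\text{ for some }i\bigr)
 \le\mu^\theta/\lambda.
\]
\end{lemma}
\begin{proof}
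Let $F_i$ consist of the flags with $z\in P_i$ and $\nu_\ell(P_i)>\lambda$. Each
point occurs in at most one $F_i$, and each line in at most $1/\lambda$ of them.
By \eqref{eq:minimal},
\[
 \frac{\cost(\Omega)}\lambda\ge\sum_i\cost(F_i)
 \ge\mu^{-\theta}\cost(\Omega)\sum_i\PP(F_i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:residues}]
Write $w=w_p$. Let $K=\lceil2J/\gamma\rceil$ and $\eta=\gamma/(16(K+1))$, and
define
\[
 \lambda_0=\eta,\qquad\mu_j=(\eta\lambda_{j-1})^{1/\theta},\qquad
 \lambda_j=\eta\mu_j\qquad(1\le j\le K+1).
\]
We take $R=\lceil\mu_{K+1}^{-4}\rceil$, so that $\kappa(\Omega)\le\mu_{K+1}$.

For $x\in\Q$ and $t\in\Z$, let $B(x,t)=\{y\in\Q:v_p(y-x)\ge t\}$. Any two such
balls are nested or disjoint. For $i=1,2$, let $\pi_i$ be the distribution of
$z_i$, and let $\pi_{i,\ell}$ be its conditional distribution given $\ell$. Define
\begin{align*}
 a_{i,j}(z)&=\min\{t\in\Z:\pi_i(B(z_i,t))\le\mu_j\},\\
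 d_j(z,\ell)&=\min\{t\in\Z:\pi_{1,\ell}(B(z_1,t))\le\lambda_j\}.
\end{align*}
The first number is finite by \eqref{eq:atoms}. The second is $+\infty$ if no
such $t$ exists. Since $\ell$ has slope $s$,
\begin{equation}\label{eq:shift}
 \pi_{2,\ell}\bigl(B(z_2,t+v_p(s))\bigr)=\pi_{1,\ell}\bigl(B(z_1,t)\bigr).
\end{equation}

We claim that, outside an event of probability at most $\gamma/4$,
\begin{equation}\label{eq:interlace}
 d_{j-1}\le a_{1,j}\le d_j,\qquad d_{j-1}\le a_{2,j}-v_p(s)\le d_j
 \qquad(1\le j\le K+1).
\end{equation}
Fix $i$ and $j$. The balls $B(z_i,a_{i,j}(z))$ are maximal among the balls of
$\pi_i$-mass at most $\mu_j$, so any two of them are equal or disjoint. By
Lemma~\ref{lem:expansion},
\begin{equation}\label{eq:light}
 \pi_{i,\ell}\bigl(B(z_i,a_{i,j}(z))\bigr)\le\lambda_{j-1}
\end{equation}
outside an event of probability at most $\mu_j^\theta/\lambda_{j-1}=\eta$.

By \eqref{eq:atoms}, every ball of $\pi_i$-mass greater than $\mu_j$ contains a
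minimal ball with this property. The minimal ones are disjoint. Choosing a point
in each gives a set $\mathcal T_{i,j}\subset\Q$ of size at most $1/\mu_j$ such that
\begin{equation}\label{eq:net}
 B(z_i,a_{i,j}(z)-1)\cap\mathcal T_{i,j}\ne\varnothing\qquad\text{for every flag.}
\end{equation}
Fix a line $\ell$ and $x\in\mathcal T_{i,j}$. Consider the flags on $\ell$ for
which the ball in \eqref{eq:net} contains $x$ and has $\pi_{i,\ell}$-mass at most
$\lambda_j$. Their balls are nested, and the largest one contains $z_i$ for all
these flags. They therefore have conditional probability at most $\lambda_j$.
Summing over $x$ shows that
\begin{equation}\label{eq:heavy}
 \pi_{i,\ell}\bigl(B(z_i,a_{i,j}(z)-1)\bigr)>\lambda_j
\end{equation}
outside an event of probability at most $\lambda_j/\mu_j=\eta$. In view of
\eqref{eq:shift}, the estimates \eqref{eq:light} and \eqref{eq:heavy} give the
lower and upper bounds in \eqref{eq:interlace}. The total exceptional probability
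is at most $4(K+1)\eta=\gamma/4$, as claimed.

The function $f_j=a_{2,j}-a_{1,j}$ depends only on the point $z$. When
\eqref{eq:interlace} holds, $d_0,\dots,d_K$ are finite and
\[
 \sum_{j=1}^K|v_p(s)-f_j(z)|\le\sum_{j=1}^K(d_j-d_{j-1})=d_K-d_0.
\]
On the other hand, the variable
\[
 \frac1{Kw}\sum_{j=1}^K\min\{|v_p(s)-f_j(z)|,w\}
\]
takes values in $[0,1]$ and has mean at least $\gamma$, by \eqref{eq:spread}. It
is therefore at least $\gamma/2$ with probability at least $\gamma/2$. Let
$\mathcal D$ be the set of flags that satisfy \eqref{eq:interlace} and
\begin{equation}\label{eq:depth}
 d_K-d_0\ge Jw.
\end{equation}
Since $\gamma K/2\ge J$, we have shown that $\PP(\mathcal D)\ge\gamma/4$.

Lines on which $\mathcal D$ has conditional probability at most $\lambda_0$
contribute at most $\lambda_0\le\gamma/8$ to $\PP(\mathcal D)$. Let
$(z,\ell)\in\mathcal D$ lie on any other line. These flags have probability at
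least $\gamma/8$, so it suffices to approximate their slopes.

The ball $B(z_1,d_0(z,\ell))$ has $\pi_{1,\ell}$-mass at most $\lambda_0$. Hence
there is $(z',\ell)\in\mathcal D$ with $z_1'$ outside it. Both this ball and
$B(z_1',d_0(z',\ell))$ are maximal among the balls of $\pi_{1,\ell}$-mass at most
$\lambda_0$, so they are disjoint. Thus
\[
 e:=v_p(z_1-z_1')\le\min\{d_0(z,\ell),d_0(z',\ell)\}-1.
\]
By \eqref{eq:interlace} and \eqref{eq:depth}, at both $z$ and $z'$ we have
\[
 a_{1,K+1}-1\ge e+Jw,\qquad a_{2,K+1}-1\ge e+v_p(s)+Jw.
\]
Note that $v_p(z_2-z_2')=e+v_p(s)$. So for $i=1,2$, \eqref{eq:net} provides
$x_i,x_i'\in\mathcal T_{i,K+1}$ such that $v_p(z_i-x_i)$ and $v_p(z_i'-x_i')$ are
at least $v_p(z_i-z_i')+Jw$. It follows that
\[
 \frac{x_i-x_i'}{z_i-z_i'}\in1+p^{Jw}\Z_p\qquad(i=1,2).
\]
Since $Jw\ge1$, the number $\sigma=(x_2-x_2')/(x_1-x_1')$ is defined and nonzero,
and $s/\sigma\in1+p^{Jw}\Z_p$. There are at most $\mu_{K+1}^{-4}\le R$
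possibilities for $\sigma$. This proves \eqref{eq:residues}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
We combine Theorem~\ref{thm:incidence} with one further proposition, which is
applied to both group operations. For a finite subset $A$ of an abelian group,
let $E_j(A)$ be its $j$-fold energy and let $A^{(j)}$ be its $j$-fold product set.
Put
\[
 T_j(A)=E_j(A)^{1/j}=\|\widehat{\mathbf1_A}\|_{2j}^2.
\]
For nonempty $A$, this is nondecreasing in $j$ and lies in $[1,|A|^2]$.

\begin{proposition}\label{prop:structure}
For every $0<\eta<1$ and every integer $h_0\ge2$, there are integers $m\ge2$ and
$n_0$ with the following property. Let $n\ge n_0$, and let $A$ be a nonempty
subset of an abelian group with $|A|\le n$. Then there are $1\le j<m$ and a
nonempty $F\subset A\times A^{(j)}$ such that the sets
\[
 W=\{u:(x,u)\in F\},\qquad\mathcal Z=\{xu:(x,u)\in F\}
\]
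satisfy
\begin{equation}\label{eq:degrees}
 \frac{|F|}{|W|}\ge T_{h_0}(A)^{1/2}n^{-\eta},\qquad
 \frac{|F|}{|\mathcal Z|}\ge T_{h_0}(A)\,n^{-1-2\eta},
\end{equation}
and
\begin{equation}\label{eq:fibres}
 \Psi_m\bigl(\{x:(x,z/x)\in F\}\bigr)\le n^\eta\qquad(z\in\mathcal Z).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon<1$ and that $n$ is large in terms of $k$ and
$\varepsilon$. We may also assume $0\notin A$, since adding $0$ to $B$ increases
$E_k^+(B)^{1/(2k)}$ by at most $1$. Put
\[
 \eta=\frac\varepsilon{5(k-1)},\qquad h_0=\max\{k,\lceil1/\eta\rceil+1\},\qquad
 \tau_+=n^{2-2\alpha+4\eta},\qquad\tau_\times=n^{1+\alpha+4\eta},
\]
and take $m$ from Proposition~\ref{prop:structure}. Let $S$ have at most $n$
elements and write $T=T_{h_0}(S)$, for either operation. H\"older's inequality
between the exponents $2$ and $2h_0$ gives
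\[
 E_k(S)\le nT^{k-1}(T/n)^{(k-1)/(h_0-1)}\le n(Tn^\eta)^{k-1}.
\]
It therefore suffices to find a partition with $T_{h_0}^+(B)\le\tau_+$ and
$T_{h_0}^\times(C)\le\tau_\times$.

Begin with $C=A$. As long as $T_{h_0}^\times(C)>\tau_\times$, apply
Proposition~\ref{prop:structure} to $C\subset\Q^\times$. At the $i$th step this
gives sets $F_i,W_i,\mathcal Z_i$. List the degrees $\#\{u:(x,u)\in F_i\}$,
$x\in C$, in decreasing order. Since $\sum_{r\le n}1/r\le1+\log n$, for some $r$
the $r$th degree is at least $|F_i|/(r(1+\log n))$. Hence there is a nonempty
$A_i\subset C$ with
\begin{equation}\label{eq:min-degree}
 \#\{u:(x,u)\in F_i\}\ge\frac{|F_i|}{|A_i|(1+\log n)}\qquad(x\in A_i).
\end{equation}
Remove $A_i$ from $C$ and continue. At the end $T_{h_0}^\times(C)\le\tau_\times$,
and $B=A\setminus C$ is the disjoint union of the $A_i$.

Suppose that $T_{h_0}^+(B)>\tau_+$. Proposition~\ref{prop:structure}, applied to
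$B$ in the additive group $\Q$, gives a set $Y$ and a nonempty
$\Gamma\subset B\times Y$. Writing $S=\{x+y:(x,y)\in\Gamma\}$, we have
\begin{equation}\label{eq:additive}
 |Y|\le|\Gamma|\,n^{-1+\alpha-\eta},\qquad|S|\le|\Gamma|\,n^{-1+2\alpha-2\eta}.
\end{equation}
Choose $i$ with $|\Gamma\cap(A_i\times Y)|\ge|\Gamma||A_i|/n$. For this index,
\eqref{eq:degrees} gives
\begin{equation}\label{eq:multiplicative}
 |W_i|\le|F_i|\,n^{-(1+\alpha)/2-\eta},\qquad
 |\mathcal Z_i|\le|F_i|\,n^{-\alpha-2\eta}.
\end{equation}

To each triple with $x\in A_i$, $(x,u)\in F_i$ and $(x,y)\in\Gamma$, attach the
flag
\begin{equation}\label{eq:elekes}
 z=(y,xu),\qquad\ell=\{(\xi_1,\xi_2):\xi_2=u(x+y-\xi_1)\}.
\end{equation}
Its slope is $-u\ne0$, and it determines the triple. Let $\Omega$ be the set of
these flags. By \eqref{eq:min-degree} and the choice of $i$,
\begin{equation}\label{eq:flags}
 \frac{|F_i||\Gamma|}{n(1+\log n)}\le|\Omega|\le n^{2m}.
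\end{equation}

A line of $\Omega$ is determined by $(u,x+y)\in W_i\times S$. A point of $\Omega$
has the form $(y,\xi)\in Y\times\mathcal Z_i$. The slopes at this point lie in the
image of a fibre in \eqref{eq:fibres} under $x\mapsto-\xi/x$, so they have
capacity at most $n^\eta$. By \eqref{eq:additive}, \eqref{eq:multiplicative} and
$\alpha\le1/3$,
\[
 \cost(\Omega)\le|W_i||S|+n^\eta|Y||\mathcal Z_i|
 \le|F_i||\Gamma|\bigl(n^{-3(1-\alpha)/2-3\eta}+n^{-1-2\eta}\bigr)
 \le2|F_i||\Gamma|\,n^{-1-2\eta}.
\]
Together with \eqref{eq:flags}, this gives
\begin{equation}\label{eq:closure}
 \cost(\Omega)\le2(1+\log n)\,n^{-\eta}|\Omega|^{1-\theta},\qquad\theta=\frac\eta{2m}.
\end{equation}
For large $n$, this contradicts Theorem~\ref{thm:incidence}. Hence
$T_{h_0}^+(B)\le\tau_+$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:structure}}
The following lemma converts an entropy estimate into a bound for capacity.

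\begin{lemma}\label{lem:entropy-capacity}
Let $1\le r\le2m$. Let $X_1,\dots,X_r$ be random elements of an abelian group,
with a common finitely supported distribution $\pi$, whose product is constant.
Put
\[
 \delta=\HH(\pi)-\frac1r\HH(X_1,\dots,X_r).
\]
For every $Q>1$ there is a set $G$ with $\Psi_m(G)\le Q$ and
\[
 \PP(X_1\notin G)\le\frac{2(\delta+\log2)}{\log Q}.
\]
\end{lemma}
\begin{proof}
Among the functions $g$ with $0\le g\le\pi$ and $N(g)\le Q^{-1/2}\sum g$, choose
one with $\sum g$ maximal. Let $G=\{x:g(x)<\pi(x)\}$. If $\Psi_m(G)>Q$, some
probability distribution $f$ on $G$ has $N(f)\le Q^{-1/2}$. Then $g+tf$ is
admissible for small $t>0$, contrary to maximality. Thus $\Psi_m(G)\le Q$.

Put $w=\pi+Q^{1/2}g$, so that $N(w)\le2$. If $z$ is the constant product, then
\[
 \sum_{x_1\cdots x_r=z}w(x_1)\cdots w(x_r)\le\int|\widehat w|^r\le N(w)^r\le2^r.
\]
By \eqref{eq:gibbs}, $\HH(X_1,\dots,X_r)+r\,\EE\log w(X_1)\le r\log2$. Equivalently,
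\[
 \EE\log\frac{w(X_1)}{\pi(X_1)}\le\delta+\log2.
\]
The logarithm is always nonnegative, and it is at least $\frac12\log Q$ when
$X_1\notin G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
Choose an even integer $q\ge4$ so large that
\[
 \zeta:=\frac3{\log(q/2)}\le\frac{\eta^3}{100},
\]
and note that $2/q\le\zeta$. Put $m=h_0q^{2q+1}$ and $L=\log n$. The numbers
$T_{h_0q^i}(A)$, $1\le i\le2q+1$, are nondecreasing and lie in $[1,n^2]$. Hence
some $h=h_0q^i$ with $1\le i\le2q$ satisfies $T_{qh}(A)\le n^{1/q}T_h(A)$. Write
$T=T_h(A)$. Since $T\ge T_{h_0}(A)$, it suffices to prove \eqref{eq:degrees} with
$T$ in place of $T_{h_0}(A)$.

Let $w\ge0$ be supported on at most $n^h$ points. Then $|\widehat w|^2$ has
integral $\sum w^2$ and is bounded by $n^h\sum w^2$. H\"older's inequality with
exponent $qh$ gives
\begin{equation}\label{eq:operator}
 \sum_z(\mathbf1_A*w)(z)^2\le T_{qh}(A)\,n^{1/q}\sum w^2\le Tn^{2/q}\sum w^2.
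\end{equation}
Consequently, any random pair $(X,U)$ in which $X\in A$ and $U$ takes at most
$n^h$ values satisfies
\begin{equation}\label{eq:entropy-operator}
 \HH(X\mid XU)+\HH(X\mid U)\le\log T+2L/q.
\end{equation}
To see this, let $(X',U')$ be a conditionally independent copy of $(X,U)$ given
the product. The quadruple has entropy $\HH(U)+\HH(X\mid U)+\HH(X\mid XU)$. Apply
\eqref{eq:gibbs} to it with the weight $w(U)w(U')$, where $w(u)=\PP(U=u)^{1/2}$,
and use \eqref{eq:operator}.

We next construct a pair for which \eqref{eq:entropy-operator} is almost an
equality. Choose a solution of $x_1\cdots x_h=y_1\cdots y_h$ in $A$ uniformly at
random, and let $X_1,\dots,X_h$ be the entries on its left side. They are
exchangeable. Put $Z_r=X_1\cdots X_r$, with $Z_0=1$, and
\[
 a_r=\HH(X_r\mid Z_r),\qquad b_r=\HH(X_r\mid Z_{r-1}),\qquad
 \bar a_r=\frac{a_1+\dots+a_r}r.
\]
The probability of a tuple $(x_1,\dots,x_h)$ depends only on its product. So,
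given $Z_r$, the tuple $(X_1,\dots,X_r)$ is uniform among the representations of
$Z_r$, and it is independent of $(X_{r+1},\dots,X_h)$. The chain rule then gives
\begin{equation}\label{eq:chain}
 \HH(X_1,\dots,X_r\mid Z_r)=r\bar a_r,\qquad
 b_r=\HH(X_r\mid X_1,\dots,X_{r-1}).
\end{equation}
The entropy of the whole solution is
$\HH(X_1,\dots,X_h)+\HH(X_1,\dots,X_h\mid Z_h)$. Therefore
\begin{equation}\label{eq:total}
 \sum_{r=1}^h(a_r+b_r)=\log E_h(A)=h\log T.
\end{equation}
For $r\le h/2$, conditional independence and exchangeability also give
\begin{equation}\label{eq:orientation}
 a_r=\HH(X_r\mid Z_r,X_{r+1},\dots,X_h)\le\HH(X_r\mid X_{r+1},\dots,X_{2r-1})=b_r.
\end{equation}

Define
\[
 e_r=\log T+2L/q-a_r-b_r,\qquad\delta_r=a_r-\bar a_r.
\]
By \eqref{eq:entropy-operator} and \eqref{eq:total}, $e_r\ge0$ and
$\sum_{r\le h}e_r=2hL/q$. By \eqref{eq:chain} and subadditivity of entropy,
$\delta_r\ge0$. Moreover, $\delta_r/(r-1)=\bar a_r-\bar a_{r-1}$ for $r\ge2$, and
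$0\le\bar a_r\le L$. It follows that
\[
 \sum_{h/q<r\le h/2}\frac{\delta_r+e_r}{r-1}\le3L,\qquad\text{while}\qquad
 \sum_{h/q<r\le h/2}\frac1{r-1}\ge\log(q/2).
\]
Fix $r$ in this range with $\delta_r+e_r\le\zeta L$. Write $X=X_r$, $U=Z_{r-1}$
and $Z=Z_r=XU$.

For each value $z$ of $Z$, apply Lemma~\ref{lem:entropy-capacity} to
$(X_1,\dots,X_r)$ conditioned on $Z=z$, with $Q=n^\eta$. By \eqref{eq:chain}, the
quantity $\delta$ of the lemma has average $\delta_r$. We obtain sets $G_z$ with
\begin{equation}\label{eq:good}
 \Psi_m(G_z)\le n^\eta,\qquad
 \PP(X\notin G_Z)\le\frac{2(\zeta L+\log2)}{\eta L}\le\frac{3\zeta}\eta.
\end{equation}
Here and below, $n$ is large in terms of $\eta$ and $h_0$.

It remains to pass from entropies to cardinalities. For a pair $(x,u)$ in the
support of $(X,U)$, put
\[
 I_U=\log\frac{\PP(U=u)}{\PP(X=x,U=u)},\qquad
 I_Z=\log\frac{\PP(Z=xu)}{\PP(X=x,U=u)},\qquad I=I_Z+(1+\eta)I_U.
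\]
These are nonnegative. By \eqref{eq:orientation} and the choice of $r$,
\begin{equation}\label{eq:information}
 \EE I=a_r+(1+\eta)b_r\ge(1+\eta/2)(a_r+b_r)\ge(1+\eta/2)\log T-2\zeta L.
\end{equation}
The three probabilities in these definitions lie in $[n^{-2h},1]$. Divide the
pairs with $x\in G_{xu}$ into $O_m(L^3)$ classes, on each of which all three vary
by a factor of at most $2$. Discard the pairs with $x\notin G_{xu}$, and also the
classes of probability less than $n^{-\zeta}$. By \eqref{eq:good}, the discarded
event $\mathcal B$ has probability at most $4\zeta/\eta<1$.

Since $X$ takes at most $n$ values, $\PP(I_U>L+t)\le e^{-t}$ for $t\ge0$, and the
same holds for $I_Z$. Hence
$\EE[I\mathbf1_{\mathcal B}]\le3(L\,\PP(\mathcal B)+1)$. By
\eqref{eq:information}, some retained pair $(x_0,u_0)$ has
\[
 I(x_0,u_0)\ge(1+\eta/2)\log T-15\zeta L/\eta.
\]
Let $F$ be its class. Then $F\subset A\times A^{(r-1)}$, and \eqref{eq:fibres}
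follows from \eqref{eq:good}. Moreover,
\[
 |F|\ge\frac{n^{-\zeta}}{2\,\PP(X=x_0,U=u_0)},\qquad
 |W|\le\frac2{\PP(U=u_0)},\qquad|\mathcal Z|\le\frac2{\PP(Z=x_0u_0)}.
\]
Put $d=|F|/|W|$ and $d'=|F|/|\mathcal Z|$. The last two displays give
\begin{equation}\label{eq:lower}
 d'd^{1+\eta}\ge\tfrac1{64}\,T^{1+\eta/2}n^{-15\zeta/\eta-3\zeta}
 \ge T^{1+\eta/2}n^{-\eta^2/2}.
\end{equation}
Cauchy--Schwarz and \eqref{eq:operator} with $w=\mathbf1_W$ give
$dd'\le Tn^{2/q}\le Tn^{\eta^2/2}$. Comparing this with \eqref{eq:lower} yields
$d\ge T^{1/2}n^{-\eta}$. Finally, $d\le n$ and \eqref{eq:lower} yield
$d'\ge Tn^{-1-2\eta}$. This proves \eqref{eq:degrees}.
\end{proof}

\section{Sets with few prime factors}\label{sec:few}
For $x\in\Q^\times$, let $\omega(x)$ be the number of primes with $v_p(x)\ne0$.
When this number is small, we can remove the primes one at a time and avoid
heights altogether.

\begin{theorem}\label{thm:few}
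For every $k\ge2$ and $\varepsilon>0$ there is $\delta>0$ such that the conclusion
of Theorem~\ref{thm:main} holds, independently of Theorem~\ref{thm:vojta}, for
all sets $A$ of $n$ nonzero rationals with $\omega(x)\le\delta\log n$ for every
$x\in A$.
\end{theorem}
\begin{proof}
Propositions~\ref{prop:valuations}, \ref{prop:residues} and~\ref{prop:structure}
do not use Theorem~\ref{thm:vojta}. Fix $m$ and $\theta$, and let $R=R(1)$. We
claim that if $\Omega$ is nonempty and all its slopes satisfy $\omega(s)\le K$,
then
\begin{equation}\label{eq:few}
 \kappa(\Omega)\ge\frac1R\Bigl(\frac\gamma{8R}\Bigr)^{K/\gamma}.
\end{equation}
We may assume that $\Omega$ is minimal. Call a prime \emph{active} if $v_p(s)$ is
not constant. For an active prime, \eqref{eq:spread} with $f=0$ gives
$\PP(v_p(s)\ne0)\ge\gamma$. Hence there are at most $K/\gamma$ active primes.

Suppose that $\kappa(\Omega)<1/R$. By \eqref{eq:atoms} there are more than two
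slopes, so some prime $p$ is active. By Proposition~\ref{prop:residues}, $v_p(s)$
takes some value with probability at least $\gamma/(8R)$. Restrict to the flags
with this value, and then pass to a subset minimizing $\kappa$. This multiplies
$\kappa$ by at most $8R/\gamma$ and lowers the number of active primes. After at
most $K/\gamma$ such steps we have $\kappa\ge1/R$, which proves \eqref{eq:few}.

The slopes in \eqref{eq:elekes} are, up to sign, products of fewer than $m$
elements of $A$. We may therefore take $K=m\delta\log n$. For small $\delta$,
\eqref{eq:few} gives $\kappa(\Omega)\ge R^{-1}n^{-\eta/2}$. This again contradicts
\eqref{eq:closure} for large $n$.
\end{proof}

\section{Application to Sidon sets}\label{sec:applications}
A set is an additive $B_k$ set if a sum of $k$ of its elements determines the
summands up to order. Multiplicative $B_k$ sets are defined in the same way.
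Sidon sets are the case $k=2$.

\begin{corollary}\label{cor:sidon}
Let $k\ge2$ and $\varepsilon>0$. Every set of $n$ rational numbers contains an
additive or a multiplicative $B_k$ set of size
\[
 \gg_{k,\varepsilon}n^{(2k+1)/(6k-3)-\varepsilon}.
\]
In particular, it contains an additive or a multiplicative Sidon set of size
$\gg_\varepsilon n^{5/9-\varepsilon}$.
\end{corollary}
\begin{proof}
We may assume that $n$ is large. After passing to the elements of one sign, we may
also assume that they are all positive. By \eqref{eq:symmetric}, some subset $S$
with $|S|\gg n$ has $E_k(S)\ll n^{(4k-1)/3+\varepsilon}$ in one of the
torsion-free groups $(\Q,+)$ and $(\Q_{>0},\times)$. Write this group additively.
H\"older's inequality gives
\begin{equation}\label{eq:moments}
 \int|\widehat{\mathbf1_S}|^r\ll n^{1+2(r-2)/3+\varepsilon}\qquad(2\le r\le2k).
\end{equation}

After cancellation, a failure of the $B_k$ property is a relation
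$\sum_{i=1}^rc_ix_i=0$ among distinct elements. Here the $c_i$ are nonzero
integers with $\sum c_i=0$ and $\sum|c_i|\le2k$, so $3\le r\le2k$. Multiplication
by $c_i$ preserves Haar measure on the dual of a torsion-free group. By H\"older's
inequality, the number of solutions of each such equation is therefore at most
the integral in \eqref{eq:moments}.

Keep each element of $S$ independently with probability
$t=n^{-(4k-4)/(6k-3)-\varepsilon}$. Since $(r-2)/(r-1)\le(2k-2)/(2k-1)$, the
expected number of surviving relations is
\[
 \ll\sum_{r=3}^{2k}t^rn^{1+2(r-2)/3+\varepsilon}\ll tn^{1-\varepsilon}.
\]
Deleting one element from each leaves a $B_k$ set of expected size $\gg tn$.
\end{proof}

Klurman and Pohoata conjectured that some exponent greater than $1/2$ is
admissible for Sidon sets; see \cite{RW,JM}. Shkredov \cite{Shkredov} and
Jing--Mudgal \cite{JM} proved versions in which a bounded number of
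representations is allowed. Roche-Newton and Warren \cite{RW} showed that the
exponent cannot exceed $2/3$. Corollary~\ref{cor:sidon} proves the conjecture for
integers and rationals, although it does not determine the best exponent. For
large $k$, the exponent obtained in \cite{JM} tends to zero, whereas ours stays
above $1/3$.

\end{document}
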